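\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The hip-hop is the unique action minimizing orbit of four equal masses with antisymmetry constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2000 Chenciner and Venturelli obtained a non-planar periodic motion of four equal masses, the hip-hop, by minimizing the Newtonian action under two constraints: the antisymmetry $q(t+\pi)=-q(t)$ and a spatial symmetry of order four. We prove that the second constraint is unnecessary. The hip-hop is the absolute minimum of the action among all antisymmetric loops in $\RR^3$, and it is unique up to isometries, time shifts and relabeling. The proof adapts the weighted quadratic lower bound that Barutello and Terracini devised for choreographies. We then solve the same problem in a rotating frame, where the minimizers are again unique and form a continuous family joining the rotating square to the hip-hop.
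\end{abstract}

{\bf Subj-class:} Dynamical Systems, Variational Methods.

{\bf MSC-class:} 70F10, 70G75, 49K15.

\section{Introduction}

Minimization of the action on symmetric loops has produced many periodic solutions of the $n$-body problem (see \cite{CM,CV,C1,FT,TV}). The method gives existence, but it seldom says which orbit the minimizer is, or whether there is only one. We answer both questions for four equal masses in space under the simplest symmetry constraint.

Consider four unit masses $q_1,\dots,q_4\in\RR^3$ obeying
\begin{equation}\label{newton}
\ddot q_j=\sum_{k\ne j}\frac{q_k-q_j}{|q_k-q_j|^3},\qquad j=1,\dots,4.
\end{equation}
The \emph{antisymmetric} loops, also called loops with the Italian symmetry \cite{DGM,CZ}, form the space
\[
\Lambda=\{q\in H^1_{\rm loc}(\RR,(\RR^3)^4):\ q(t+\pi)=-q(t)\ \text{for all } t\}.
\]
Collisions are allowed in $\Lambda$. The action over half a period is
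\begin{equation}\label{action}
\cA(q)=\int_0^\pi\Big(\frac12\sum_j|\dot q_j|^2+\sum_{j<k}\frac1{|q_j-q_k|}\Big)dt\ \in(0,+\infty].
\end{equation}
We identify $\RR^3$ with $\CC\times\RR$. Chenciner and Venturelli \cite{CV} minimized $\cA$ among the loops of $\Lambda$ of the special form
\begin{equation}\label{anti}
q_j(t)=\Big(i^{\,j-1}\zeta(t),\ (-1)^{j-1}\frac{w(t)}{\sqrt2}\Big),\qquad j=1,\dots,4,
\end{equation}
with $\zeta$ complex and $w$ real. They proved that the minimizers in this class are collision-free and not planar, and called them \emph{hip-hop} orbits. Our main result is the following.

\begin{theorem}\label{thm1}
There is a collision-free solution $\bar q\in\Lambda$ of (\ref{newton}), of the form (\ref{anti}), with this property: a loop minimizes $\cA$ on $\Lambda$ if and only if it is obtained from $\bar q$ by a time translation, an orthogonal transformation of $\RR^3$ and a permutation of the bodies.
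\end{theorem}

The theorem and its proof show that:
\begin{itemize}
\item[(i)] every antisymmetric minimizer has the symmetry of order four, although it was not imposed;
\item[(ii)] the hip-hop of \cite{CV} is unique up to the above transformations, and it is reversible: $\zeta(-t)=\overline{\zeta(t)}$ and $w(-t)=-w(t)$;
\item[(iii)] in a period $2\pi$ the bodies are coplanar exactly twice, when they form a square, and they form a regular tetrahedron exactly four times.
\end{itemize}

Antisymmetric minimizers were identified in even dimension by Chenciner and Desolneux \cite{CD}: the minimum is attained by the rigid rotation of a minimal central configuration. For four equal masses this gives the square in the plane (see \cite{A}) and the regular tetrahedron in every dimension $d\ge4$. The argument fails in $\RR^3$, where a tetrahedron cannot move as a relative equilibrium. For $\RR^3$, Chenciner \cite{C1,C2}, using Marchal's theorem \cite{Ma}, proved that antisymmetric minimizers of four or more bodies are collision-free and not planar. The question whether, for four equal masses, they are the hip-hop goes back to \cite{CV,C1,C2}, and we know of no earlier answer. Later work on hip-hop orbits, such as \cite{BCPS,TV,CF}, imposes (\ref{anti}) or its analogue for $2N$ bodies from the start.

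Our method comes from the paper \cite{BT} of Barutello and Terracini, who proved that the rotating regular polygon minimizes the action among simple choreographies. They use convexity to bound the potential from below through a weighted sum of squared mutual distances, with weights read off the expected minimizer. A linear eigenvalue problem then compares that sum with the kinetic energy.

Here the expected minimizer is not rigid and not explicit, so the weights depend on time. Moreover the resulting quadratic form cannot be nonnegative on all loops, since otherwise the hip-hop would also be a minimizer in $\RR^4$. We have to use the dimension. In $\RR^3$ an antisymmetric loop is coplanar at some instant, where its bodies satisfy an affine relation $\sum u_jq_j=0$. We adapt the weights to the vector $u$, so that this relation removes the negative direction of the form. The main point is that the bound obtained in this way is smallest for $u=\frac12(1,-1,1,-1)$, the relation of the square.

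The method also works in a frame rotating about the vertical axis. Theorem \ref{thm2} determines the minimizers for every angular velocity at which the action is coercive.

\medskip
Section \ref{sec2} constructs the orbit that supplies the weights. Section \ref{sec3} contains two elementary inequalities, Section \ref{sec4} the eigenvalue problem, and Section \ref{sec5} a bound on the shape of the orbit. These are combined in Section \ref{sec6} to prove Theorem \ref{thm1}. Rotating frames are treated in Section \ref{sec7}, and Section \ref{sec8} comments on the scope of the method. No step relies on a computer or on the results quoted above.

\section{Preliminaries}\label{sec2}

To treat inertial and rotating frames together, fix $\beta\in(0,\pi]$ and put
\[
S(\zeta,z)=(e^{i\beta}\zeta,-z),\qquad
\Lambda_\beta=\{q\in H^1_{\rm loc}(\RR,(\RR^3)^4):\ q_j(t+\pi)=Sq_j(t)\}.
\]
Thus $\Lambda_\pi=\Lambda$. The map $S$ is orthogonal, has determinant $-1$ and fixes no nonzero vector. On $\Lambda_\beta$ the integrand of (\ref{action}) is $\pi$-periodic, so $\cA$ is invariant under time translations.

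In the configuration (\ref{anti}), with $\rho=|\zeta|$, the pairs $\{1,3\}$ and $\{2,4\}$ are at distance $2\rho$, and the other four pairs are at distance $(2\rho^2+2w^2)^{1/2}$. Set
\begin{equation}\label{ab}
a=(2\rho^2+2w^2)^{-3/2},\qquad b=(2\rho)^{-3}.
\end{equation}
Then (\ref{newton}) reduces to $\ddot\zeta=-2(a+b)\zeta$ and $\ddot w=-4aw$.

\begin{definition}
A \emph{reference orbit} consists of smooth functions $\rho>0$ and $w$ on $\RR$, and a constant $J>0$, such that:
\begin{itemize}
\item[(R1)] $\rho(-t)=\rho(t)=\rho(\pi-t)$, $\ -w(-t)=w(t)=w(\pi-t)$, $\ w\ge0$ on $[0,\pi]$, and $J\int_0^\pi\rho^{-2}dt=\beta$;
\item[(R2)] $\ddot\rho=J^2\rho^{-3}-2(a+b)\rho$ and $\ddot w=-4aw$;
\item[(R3)] $\int_0^\pi(\dot h^2-4ah^2)\,dt\ge0$ for every $h\in H^1_0(0,\pi)$.
\end{itemize}
\end{definition}

Given a reference orbit, let
\[
\varphi(t)=J\int_0^t\rho^{-2}ds,\qquad \zeta=\rho e^{i\varphi},
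\]
and let $\bar q$ be the path (\ref{anti}). By (R1) and (R2), $\bar q$ belongs to $\Lambda_\beta$ and is a collision-free solution of (\ref{newton}).

\begin{proposition}\label{exist}
A reference orbit exists for every $\beta\in(0,\pi]$.
\end{proposition}

\begin{proof}
In this proof all integrals are over $(0,\pi/2)$. On pairs $\rho,w\in H^1(0,\pi/2)$ with $\rho\ge0$ and $w(0)=0$, consider
\[
\cB_\beta(\rho,w)=\int\Big(2\dot\rho^2+\dot w^2+\frac{2\sqrt2}{\sqrt{\rho^2+w^2}}+\frac1\rho\Big)+\frac{\beta^2}{2}\Big(\int\rho^{-2}\Big)^{-1}.
\]
If $\rho(t_0)=0$, then $\rho(t)^2\le C|t-t_0|$. In that case $\int\rho^{-2}=\infty$ and the last term is read as zero.

The last term is at least $\frac{\beta^2}{\pi}\min\rho^2$, so minimizing sequences are bounded in $H^1$. It is also lower semicontinuous under uniform convergence, being continuous at positive $\rho$ and zero elsewhere. By Fatou's lemma and weak lower semicontinuity of the norm, a minimizer $(\rho,w)$ exists. Replacing $w$ by $|w|$, we may assume $w\ge0$.

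Suppose that $\rho(t_0)=0$ for some $t_0$. Let $M=\max\rho>0$, $\rho_\delta=(\rho^2+\delta)^{1/2}$ and $I_\delta=\int\rho_\delta^{-2}$. By the Cauchy--Schwarz inequality,
\[
\int(\dot\rho^2-\dot\rho_\delta^2)=\int\frac{\delta\dot\rho^2}{\rho_\delta^2}
\ge\frac1{I_\delta}\Big(\int\frac{\sqrt\delta\,|\dot\rho|}{\rho^2+\delta}\Big)^2
\ge\frac1{I_\delta}\arctan^2\frac M{\sqrt\delta}.
\]
Also $\rho^{-1}-\rho_\delta^{-1}\ge\frac\delta2\rho_\delta^{-3}$, and $\rho_\delta^2\le(C+1)\delta$ on an interval of length $\delta$ containing $t_0$. Hence, for some $c>0$ and all small $\delta$,
\[
\cB_\beta(\rho_\delta,w)-\cB_\beta(\rho,w)
\le\frac2{I_\delta}\Big(\frac{\pi^2}4-\arctan^2\frac M{\sqrt\delta}\Big)-c\sqrt\delta
\le\Big(\frac{2\pi}{MI_\delta}-c\Big)\sqrt\delta .
\]
Since $I_\delta\to\infty$ as $\delta\to0$, this contradicts minimality. So $\rho>0$.

The Euler--Lagrange equations are now (R2), with $J=\frac\beta2(\int\rho^{-2})^{-1}$. The natural boundary conditions are $\dot\rho(0)=\dot\rho(\pi/2)=\dot w(\pi/2)=0$. Reflecting at $0$ and at $\pi/2$ gives a solution on $\RR$ that satisfies (R1).

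Finally, let $h\in H^1(0,\pi/2)$ with $h(0)=0$, and put $w_\delta=(w^2+\delta h^2)^{1/2}$. Then $\dot w_\delta^2\le\dot w^2+\delta\dot h^2$ almost everywhere, and so
\[
0\le\cB_\beta(\rho,w_\delta)-\cB_\beta(\rho,w)\le\delta\int(\dot h^2-4ah^2)+o(\delta).
\]
Applying this to $h(t)$ and to $h(\pi-t)$ proves (R3).
\end{proof}

The last variation exploits the convexity of the Dirichlet integral as a function of $w^2$, a device familiar from \cite{BBL}.

\section{Some inequalities}\label{sec3}

The first inequality will compare the weights attached to different affine relations. We bound a function by an interpolating polynomial and then use moment identities, as in the linear programming bounds for energy \cite{CK}.

\begin{proposition}\label{alg}
Let $u\in\RR^4$ satisfy $\sum u_j=0$ and $\sum u_j^2=1$, and put $x_{jk}=1+4u_ju_k$. If $-\frac12<\varepsilon\le\frac13$, then $1+\varepsilon x_{jk}>0$ for $j\ne k$, and
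\begin{equation}\label{algineq}
\sum_{j<k}(1+\varepsilon x_{jk})^{1/3}\ge4+2(1+2\varepsilon)^{1/3}.
\end{equation}
For $\varepsilon\ne0$, equality holds only if $|u_j|=\frac12$ for every $j$.
\end{proposition}

\begin{proof}
Put $U_j=2u_j$. We have $U_1U_2\ge-\frac12(U_1^2+U_2^2)\ge-2$. Moreover $|U_1+U_2|=\frac12|U_1+U_2-U_3-U_4|\le2$, so $U_1U_2\le1$. The same holds for every pair. Therefore
\[
-1\le x_{jk}\le2,
\]
and $1+\varepsilon x_{jk}>0$.

The $U_j$ are the roots of a polynomial $X^4-2X^2-e_3X+e_4$. By Newton's identities, their power sums $P_m$ are
\[
P_1=0,\quad P_2=4,\quad P_3=3e_3,\quad P_4=8-4e_4,\quad P_6=16+3e_3^2-12e_4 .
\]
Let $D=1-e_4=\frac14\sum(U_j^2-1)^2\ge0$. For $m=1,2,3$, the sum $\sum_{j<k}(U_jU_k)^m=\frac12(P_m^2-P_{2m})$ equals $-2$, $\ 6-2D$ and $3e_3^2-2-6D$ respectively. Summing over the six pairs, we get
\begin{equation}\label{mom}
\sum x_{jk}=4,\qquad \sum x_{jk}^2=8-2D,\qquad \sum x_{jk}^2(2-x_{jk})=8D-3e_3^2 .
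\end{equation}

The case $\varepsilon=0$ is trivial, so let $\varepsilon\ne0$. For $-1\le x\le2$, Taylor's formula gives
\[
(1+\varepsilon x)^{1/3}=1+\frac{\varepsilon x}3-x^2R(x),\qquad
R(x)=\frac{2\varepsilon^2}9\int_0^1\frac{(1-s)\,ds}{(1+\varepsilon sx)^{5/3}}>0 .
\]
By the first identity in (\ref{mom}), inequality (\ref{algineq}) is equivalent to
\begin{equation}\label{goal}
\sum x_{jk}^2R(x_{jk})\le8R(2).
\end{equation}

If $\varepsilon<0$, then $R$ is increasing, and the left side of (\ref{goal}) is at most $(8-2D)R(2)$.

If $\varepsilon>0$, then $R$ is decreasing and convex, so
\[
R(x)\le R(2)+\frac{2-x}3\big(R(-1)-R(2)\big).
\]
With (\ref{mom}) this yields
\[
\sum x_{jk}^2R(x_{jk})\le8R(2)-\frac{2D}3\big(7R(2)-4R(-1)\big).
\]
It remains to check that $4R(-1)<7R(2)$. The integral formula shows that $R(-1)/R(2)$ increases with $\varepsilon$, so it suffices to take $\varepsilon=\frac13$. Since $0.8735^3<\frac23$ and $1.1857^3>\frac53$, we then have
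\[
4R(-1)=4\Big(\frac89-\Big(\frac23\Big)^{1/3}\Big)<0.062,\qquad
7R(2)=\frac74\Big(\frac{11}9-\Big(\frac53\Big)^{1/3}\Big)>0.063 .
\]
In both cases (\ref{goal}) holds, and it is strict unless $D=0$.
\end{proof}

The second inequality concerns the functions
\begin{equation}\label{gF}
g(y)=\Big(\frac2{1+y^2}\Big)^{3/2},\qquad F(y)=\big(1-g(y)\big)y,\qquad y\ge0 .
\end{equation}

\begin{proposition}\label{scalar}
Let $y\ge0$, $-1\le s\le\frac45$ and $y^2\ge1+s$. Then $F(y)\ge\frac{13}{20}s$ if $s\ge0$, and $F(y)\ge\frac45s$ if $s\le0$.
\end{proposition}

\begin{proof}
With $\sigma=((1+y^2)/2)^{1/2}$ we can write
\[
F(y)=(y^2-1)\Theta(y),\qquad \Theta(y)=\frac y{1+y^2}\Big(1+\frac1{\sigma^2+\sigma}\Big).
\]
On $[1,\infty)$ the function $F$ is increasing and $\Theta$ is decreasing. Hence, for $s\ge0$,
\[
F(y)\ge F(\sqrt{1+s})\ge s\,\Theta(3/\sqrt5),\qquad \Theta(3/\sqrt5)=0.664\ldots>\tfrac{13}{20}.
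\]
Now let $s\le0$. If $y\ge1$, then $F(y)\ge0$. If $y<1$, then $\sigma^2+\sigma\ge2\sigma^2=1+y^2$, so
\[
\Theta(y)\le\frac{y(2+y^2)}{(1+y^2)^2}.
\]
The right side is largest where $y^4+3y^2=2$, and its value there is $0.787\ldots<\frac45$. Thus $F(y)\ge\frac45(y^2-1)\ge\frac45s$.
\end{proof}

\section{An eigenvalue problem}\label{sec4}

Fix a reference orbit. Let $H$ be the space of maps $h\in H^1_{\rm loc}(\RR,\RR^3)$ with $h(t+\pi)=Sh(t)$, and define on $H$
\[
\cQ_1(h)=\int_0^\pi\big(|\dot h|^2-2(a+b)|h|^2\big)dt,\qquad
\cQ_2(h)=\int_0^\pi\big(|\dot h|^2-4a|h|^2\big)dt .
\]

\begin{lemma}\label{eig1}
$\cQ_1(h)\ge0$ for every $h\in H$. If $\beta<\pi$, equality holds exactly for $h=(c\,\zeta,0)$ with $c\in\CC$. If $\beta=\pi$, it holds exactly for $h=\rho\,(A\cos\varphi+B\sin\varphi)$ with $A,B\in\RR^3$.
\end{lemma}

\begin{proof}
Write $h(t)=\rho(t)k(\varphi(t))$. Since $\varphi(t+\pi)=\varphi(t)+\beta$, we have $k(\varphi+\beta)=Sk(\varphi)$. Let a prime denote $d/d\varphi$. By (R2),
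\[
|\dot h|^2-2(a+b)|h|^2=\frac d{dt}\big(\rho\dot\rho|k|^2\big)+\frac{J^2}{\rho^2}\big(|k'|^2-|k|^2\big).
\]
Therefore
\[
\cQ_1(h)=J\int_0^\beta\big(|k'|^2-|k|^2\big)d\varphi .
\]
The horizontal part of $k$ has a Fourier expansion with frequencies $1+2\pi m/\beta$, and the vertical part has frequencies $(2m+1)\pi/\beta$, where $m\in\ZZ$. All these numbers have modulus at least one. For $\beta<\pi$, only the horizontal frequency $1$ has modulus one. For $\beta=\pi$, the frequencies $\pm1$ occur in both parts. Parseval's identity gives the result.
\end{proof}

\begin{lemma}\label{eig2}
$\cQ_2(h)\ge0$ for every $h\in H$ with $h(0)=0$. If $w\not\equiv0$, equality holds exactly when $h=wE$ on $[0,\pi]$ for some $E\in\RR^3$.
\end{lemma}

\begin{proof}
We have $h(\pi)=Sh(0)=0$, so (R3) applies to each coordinate of $h$. In case of equality, each coordinate minimizes the form in (R3). It then solves $\ddot f=-4af$ with $f(0)=0$, and so it is a multiple of $w$. The converse follows by integration by parts.
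\end{proof}

\section{An estimate on the shape}\label{sec5}

We shall use Proposition \ref{alg} with $1+2\varepsilon=b/a$, so we need $b/a\le\frac53$ along the reference orbit. Set
\[
\ell=\frac\beta2\le\frac\pi2,\qquad y=\frac w\rho,\qquad v=\frac{4J^2}\rho .
\]
By (\ref{ab}) and (\ref{gF}), $a/b=g(y)$. We regard $y$, $v$ and $g=g(y)$ as functions of $\varphi\in[0,\ell]$, which corresponds to $t\in[0,\pi/2]$.

From $d/d\varphi=J^{-1}\rho^2\,d/dt$ we get $(1/\rho)'=-\dot\rho/J$ and $y'=(\dot w\rho-w\dot\rho)/J$. Differentiating again, and using (R1), (R2) and $8b\rho^3=1$, we obtain
\begin{align}
v''+v&=1+g, & v'(0)&=v'(\ell)=0,\label{eqv}\\
y''+y&=\frac{(1-g)\,y}v, & y(0)&=y'(\ell)=0.\label{eqy}
\end{align}
Since $\sin\ell\ne0$, problem (\ref{eqv}) determines $v$ from $g$:
\begin{equation}\label{green}
v(\varphi)=1+\frac{\cos(\ell-\varphi)}{\sin\ell}\int_0^\varphi g\cos s\,ds+\frac{\cos\varphi}{\sin\ell}\int_\varphi^\ell g\cos(\ell-s)\,ds .
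\end{equation}

Define
\[
\beta_*=\pi\sqrt{\frac{4+\sqrt2}8}=(0.822\ldots)\,\pi .
\]

\begin{lemma}\label{planar}
A reference orbit with $w\equiv0$ exists if and only if $\beta\le\beta_*$. In that case $\rho$ is constant and $\bar q$ is a uniformly rotating square.
\end{lemma}

\begin{proof}
If $w\equiv0$, then $g=2\sqrt2$, and (\ref{green}) shows that $\rho$ is constant. For $w\equiv0$ and constant $\rho$, conditions (R1) and (R2) amount to $J=\rho^2\beta/\pi$ and $2(a+b)=(\beta/\pi)^2$. These determine $\rho$ and $J$. Then
\[
4a=\frac{2g}{1+g}\Big(\frac\beta\pi\Big)^2=\Big(\frac\beta{\beta_*}\Big)^2 .
\]
By the Poincar\'e inequality, (R3) holds if and only if $4a\le1$.
\end{proof}

\begin{proposition}\label{shape}
Along every reference orbit, $2^{-3/2}\le b/a<\frac53$. If $w\not\equiv0$, then $y$ is strictly increasing on $[0,\ell]$. If $\beta=\pi$, then $y(\ell)>1$.
\end{proposition}

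\begin{proof}
The lower bound is clear, and so is the upper bound when $w\equiv0$. Assume $w\not\equiv0$; by Lemma \ref{planar} this is always the case for $\beta=\pi$. Then $w>0$ on $(0,\pi)$, because a nontrivial nonnegative solution of $\ddot w=-4aw$ has no interior zero. Put $Y=y(\ell)$.

\emph{Step 1: monotonicity.} By (\ref{green}), $v\ge1$. Hence $y''=-(v-1+g)y/v<0$ on $(0,\ell]$. Since $y'(\ell)=0$, the function $y$ is strictly increasing, and $g$ is strictly decreasing. Differentiating (\ref{green}) gives
\[
v'(\varphi)\sin\ell=\sin(\ell-\varphi)\int_0^\varphi g\cos s\,ds-\sin\varphi\int_\varphi^\ell g\cos(\ell-s)\,ds .
\]
Replacing $g$ by its value at $\varphi$ in both integrals can only decrease the right side, and makes it zero. So $v$ is nondecreasing.

\emph{Step 2: $v(\ell)\le\frac95v(0)$.} Let $\lambda=\frac95$. Since $1-\lambda\cos\ell\le1-\cos\ell\le\sin\ell$, we have
\[
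\cos s-\lambda\cos(\ell-s)\le(\cos s-\lambda\sin s)\sin\ell\qquad(0\le s\le\ell).
\]
Using (\ref{green}) and $0<g\le2\sqrt2$, we find
\begin{align*}
v(\ell)-\lambda v(0)&\le1-\lambda+2\sqrt2\int_0^{\pi/2}(\cos s-\lambda\sin s)^+ds\\
&=-\frac45+2\sqrt2\big(\sqrt{1+\lambda^2}-\lambda\big)<-0.8+0.74<0 .
\end{align*}

\emph{Step 3: comparison with a sine.} Let $\nu=\pi/\beta\ge1$, so that $\nu\ell=\pi/2$, and put
\[
W=y'\sin\nu\varphi-\nu y\cos\nu\varphi .
\]
Then $W(0)=W(\ell)=0$, and by (\ref{eqy})
\begin{equation}\label{wr}
W'=\big[(\nu^2-1)v+1-g\big]\frac{y\sin\nu\varphi}v .
\end{equation}
The bracket is strictly increasing by Step 1, and $W'$ has integral zero. So $W'$ is first negative and then positive. For $\beta=\pi$ the bracket is $1-g$, and this gives $Y>1$.

For every $\beta$ it follows that $W\le0$. Thus $y/\sin\nu\varphi$ is nonincreasing on $(0,\ell]$, and
\begin{equation}\label{sine}
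y\ge Y\sin\nu\varphi .
\end{equation}
Now integrate (\ref{wr}), drop the nonnegative term containing $\nu^2-1$, and substitute $c=\cos\nu\varphi$. The result is
\begin{equation}\label{bal}
\int_0^1\frac{F(y)}v\,dc\le0 .
\end{equation}

\emph{Step 4: $Y^2<\frac95$.} Suppose instead that $Y^2\ge\frac95$. By (\ref{sine}), $y^2\ge1+s(c)$, where $s(c)=\frac45-\frac95c^2$. This function changes sign at $c=\frac23$, and
\[
\int_0^{2/3}s\,dc=\frac{16}{45},\qquad\int_{2/3}^1s\,dc=-\frac7{45}.
\]
Proposition \ref{scalar} and Steps 1 and 2 give
\[
\int_0^1\frac{F(y)}v\,dc\ge\frac{13}{20}\cdot\frac{16}{45\,v(\ell)}-\frac45\cdot\frac7{45\,v(0)}
\ge\frac{10.4-10.08}{45\,v(\ell)}>0,
\]
which contradicts (\ref{bal}).

Hence $b/a=((1+y^2)/2)^{3/2}<(7/5)^{3/2}<\frac53$ for $t\in[0,\pi/2]$. By (R1) the bound holds for all $t$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec6}

Fix $\beta\in(0,\pi]$ and a reference orbit, and put
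\[
m_\beta=\frac32\int_0^\pi\big(4a^{1/3}+2b^{1/3}\big)dt .
\]
To each unit vector $u\in\RR^4$ with $\sum u_j=0$ we attach a quadratic functional $\cA_u$, in such a way that:
\begin{itemize}
\item[(a)] $\cA(q)\ge\cA_u(q)$ for every $q\in\Lambda_\beta$;
\item[(b)] $\cA_u(q)\ge m_\beta$ whenever $\sum u_jq_j(0)=0$;
\item[(c)] both are equalities for $q=\bar q$ and $u=\bar u:=\frac12(1,-1,1,-1)$.
\end{itemize}

For $e\in\RR^4$ write $q[e]=\sum e_jq_j$. If $q\in\Lambda_\beta$, then $q[e]\in H$. Let $r_{jk}=|q_j-q_k|$. If the entries of $e$ and of $f$ have sum zero, then
\begin{equation}\label{gram}
q[e]\cdot q[f]=-\frac12\sum_{j,k}e_jf_k\,r_{jk}^2 .
\end{equation}

Define the weights
\[
\mu_{jk}(t)=\frac{a+b}2+2(b-a)u_ju_k=a\,(1+\varepsilon x_{jk}),\qquad\varepsilon=\frac{b-a}{2a}.
\]
By Proposition \ref{shape}, $-\frac12<\varepsilon<\frac13$. Proposition \ref{alg} then shows that $\mu_{jk}>0$ and that, at every time,
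\begin{equation}\label{weights}
\sum_{j<k}\mu_{jk}^{1/3}\ge4a^{1/3}+2b^{1/3}.
\end{equation}
Set
\[
\cA_u(q)=\int_0^\pi\Big(\frac12\sum_j|\dot q_j|^2-\frac12\sum_{j<k}\mu_{jk}r_{jk}^2+\frac32\sum_{j<k}\mu_{jk}^{1/3}\Big)dt .
\]
Property (a) follows from the convexity of $1/r$ as a function of $r^2$, in the form
\begin{equation}\label{tangent}
\frac1r\ge\frac32\mu^{1/3}-\frac12\mu r^2,\qquad\text{with equality only for } r=\mu^{-1/3}.
\end{equation}

To prove (b), complete $f_0=\frac12(1,1,1,1)$ and $u$ to an orthonormal basis $f_0,f_1,f_2,u$ of $\RR^4$. Then
\[
\sum_{j<k}r_{jk}^2=4\big(|q[f_1]|^2+|q[f_2]|^2+|q[u]|^2\big),\qquad
\sum_{j<k}u_ju_k\,r_{jk}^2=-|q[u]|^2 .
\]
Hence
\[
\sum_{j<k}\mu_{jk}r_{jk}^2=2(a+b)\big(|q[f_1]|^2+|q[f_2]|^2\big)+4a\,|q[u]|^2,
\]
and therefore
\begin{equation}\label{split}
\begin{split}
\cA_u(q)={}&\frac12\int_0^\pi|\dot q[f_0]|^2dt+\frac12\Big(\cQ_1(q[f_1])+\cQ_1(q[f_2])+\cQ_2(q[u])\Big)\\
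&+\frac32\int_0^\pi\sum_{j<k}\mu_{jk}^{1/3}dt .
\end{split}
\end{equation}
If $q[u](0)=0$, the first line is nonnegative by Lemmas \ref{eig1} and \ref{eig2}. The second line is at least $m_\beta$ by (\ref{weights}). This proves (b).

For $u=\bar u$ we have $\mu_{13}=\mu_{24}=b$, and the other four weights equal $a$. So $\mu_{jk}=|\bar q_j-\bar q_k|^{-3}$. Take $f_1=(1,0,-1,0)/\sqrt2$ and $f_2=(0,1,0,-1)/\sqrt2$. Then
\begin{equation}\label{comp}
\bar q[f_0]=0,\quad\bar q[f_1]=\sqrt2\,(\zeta,0),\quad\bar q[f_2]=\sqrt2\,(i\zeta,0),\quad\bar q[\bar u]=\sqrt2\,(0,w).
\end{equation}
Thus (\ref{weights}) and (\ref{tangent}) are equalities, and the first line of (\ref{split}) vanishes. This proves (c).

\begin{proposition}\label{main}
The minimum of $\cA$ on $\Lambda_\beta$ is $m_\beta=\cA(\bar q)$. Every minimizer $q$ satisfies, after a time translation and a permutation of the bodies:
\begin{itemize}
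\item[(E1)] $q[f_0]=0$, and $\cQ_1(q[f_1])=\cQ_1(q[f_2])=\cQ_2(q[\bar u])=0$;
\item[(E2)] the vectors $q[f_1],q[f_2],q[\bar u]$ are mutually orthogonal at all times, with lengths $\sqrt2\rho$, $\sqrt2\rho$, $\sqrt2|w|$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $q\in\Lambda_\beta$. Since $\det S=-1$, the continuous function
\[
\det(q_2-q_1,\ q_3-q_1,\ q_4-q_1)
\]
takes opposite values at $t=0$ and $t=\pi$. So it has a zero, which we move to $t=0$ by a time translation. The four points $q_j(0)$ are then affinely dependent: there is a unit vector $u$ with $\sum u_j=0$ and $q[u](0)=0$. By (a), (b) and (c), $\cA(q)\ge m_\beta=\cA(\bar q)$.

Suppose that $\cA(q)=m_\beta$. Then (\ref{weights}) is an equality at all times, by continuity. At $t=0$ we have $b/a=2^{-3/2}$, so $\varepsilon\ne0$, and Proposition \ref{alg} gives $|u_j|=\frac12$ for all $j$. After a permutation, $u=\bar u$.

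Each term in the first line of (\ref{split}) vanishes. In particular $q[f_0]$ is constant and fixed by $S$, hence zero. This proves (E1).

Equality in (\ref{tangent}) gives $r_{jk}=|\bar q_j-\bar q_k|$ at all times. By (\ref{gram}) and (\ref{comp}), this proves (E2).
\end{proof}

We can now conclude. Let $\beta=\pi$, take a reference orbit from Proposition \ref{exist}, and let $q$ be a minimizer normalized as in Proposition \ref{main}. By Lemma \ref{planar}, $w\not\equiv0$. By (E1) and Lemmas \ref{eig1} and \ref{eig2}, there are constant vectors $A_n,B_n,E\in\RR^3$ such that, on $[0,\pi]$,
\[
q[f_n]=\sqrt2\,\rho\,(A_n\cos\varphi+B_n\sin\varphi)\quad(n=1,2),\qquad q[\bar u]=\sqrt2\,wE .
\]
By (E2), the three vectors
\[
A_1\cos\varphi+B_1\sin\varphi,\qquad A_2\cos\varphi+B_2\sin\varphi,\qquad E
\]
are orthonormal for every $\varphi\in(0,\pi)$. It follows that $A_1,B_1,E$ is an orthonormal basis. After an orthogonal transformation we may assume that it is the standard one. Then
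\[
A_2\cos\varphi+B_2\sin\varphi=\pm(ie^{i\varphi},0),
\]
with a constant sign. Exchanging bodies $2$ and $4$ reverses $q[f_2]$ and leaves the other three components unchanged, so we may take the plus sign. Comparing with (\ref{comp}), we get $q=\bar q$.

Conversely, time translations, orthogonal transformations and permutations preserve $\Lambda$ and $\cA$. Theorem \ref{thm1} is proved. \qed

\medskip
Statement (i) of the Introduction is now immediate. The class used in \cite{CV} contains $\bar q$, so its minimizers also minimize on $\Lambda$; together with (R1) this gives (ii). For (iii), the configuration (\ref{anti}) is coplanar exactly when $w=0$, and it is a regular tetrahedron exactly when $|y|=1$. By Proposition \ref{shape}, $y$ increases strictly from $0$ to a value above $1$ as $t$ runs through $[0,\pi/2]$, and (R1) gives the rest of the period.

\section{Minima in rotating frames}\label{sec7}

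Consider a loop that is antisymmetric in a frame rotating about the vertical axis with angular velocity $\omega$. In the inertial frame it is a path satisfying the condition that defines $\Lambda_\beta$, with $\beta=\pi(1+\omega)$.

Adding $2$ to $\omega$ does not change this condition, and changing the sign of $\omega$ amounts to a reflection in a vertical plane. If $\omega$ is an odd integer the action is not coercive: four bodies at rest in the horizontal plane, far from each other, have arbitrarily small action. So Theorem \ref{thm1} and the next result cover all coercive cases.

\begin{theorem}\label{thm2}
Let $0<\beta<\pi$. The minimizer of $\cA$ on $\Lambda_\beta$ is unique up to time translations, permutations of the bodies, rotations about the vertical axis and reflection in the horizontal plane. It is a collision-free solution of the form (\ref{anti}). Moreover:
\begin{itemize}
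\item[(i)] if $\beta\le\beta_*$, it is the square rotating with angular velocity $\beta/\pi$;
\item[(ii)] if $\beta>\beta_*$, it is neither planar nor rigid;
\item[(iii)] normalized as a reference orbit, it depends continuously on $\beta\in(0,\pi]$, for locally uniform convergence.
\end{itemize}
\end{theorem}

\begin{proof}
Take any reference orbit, and let $q$ be a minimizer normalized as in Proposition \ref{main}. By (E1) and Lemma \ref{eig1}, $q[f_n]=(c_n\zeta,0)$ for $n=1,2$. By (E2), $|c_1|=\sqrt2$ and $c_2=\pm ic_1$. After a rotation about the vertical axis, and possibly an exchange of bodies $2$ and $4$, we have $c_1=\sqrt2$ and $c_2=i\sqrt2$.

Again by (E2), $q[\bar u]$ is vertical and has length $\sqrt2|w|$. Either $w\equiv0$ or $w>0$ on $(0,\pi)$. In both cases $q[\bar u]=\pm\sqrt2\,(0,w)$ on $[0,\pi]$, with a constant sign. So $q=\bar q$, up to reflection in the horizontal plane.

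The reference orbit itself is unique. Indeed, a second one gives a minimizer $\tilde q$ with $\tilde q[\bar u](0)=0$. The proof of Proposition \ref{main} applies to $\tilde q$ without translation or permutation, and (E2) shows that the two orbits have the same $\rho$ and $|w|$. This argument also applies for $\beta=\pi$.

Statement (i) now follows from Lemma \ref{planar}. If $\beta>\beta_*$, the same lemma gives $w\not\equiv0$. The bodies are then coplanar at $t=0$ but not at $t=\pi/2$, which proves (ii).

For (iii), let $\beta_n\to\beta\in(0,\pi]$. The minimizers of $\cB_{\beta_n}$ used in Proposition \ref{exist} are bounded in $H^1(0,\pi/2)$. By lower semicontinuity, each weak limit point minimizes $\cB_\beta$, and so it is the unique reference orbit for $\beta$. Hence $\rho$ and $w$ converge uniformly. Since the limit $\rho$ is positive, $J$ and $\varphi$ converge as well.
\end{proof}

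Branches of hip-hop solutions issuing from the rotating polygon are studied in \cite{BCPS,CF}, and minimizers in rotating frames with the symmetry (\ref{anti}) imposed are studied in \cite{TV}. In \cite{CF} the method of \cite{BT} is also used to find angular velocities for which the polygon minimizes in a given symmetry class. Theorem \ref{thm2} shows that, for four bodies, one continuous branch leads from the square to the hip-hop and consists of absolute minimizers, with no symmetry assumed between the bodies.

\section{Further comments}\label{sec8}

For $\beta=\pi$, the dimension of space entered the lower bound only through the existence of a coplanar instant. The same proof therefore shows that, in any $\RR^d$ with $d\ge3$, the hip-hop minimizes the action among antisymmetric loops whose four bodies are coplanar at some time. For $d\ge4$ the rotating tetrahedron has smaller action and never becomes coplanar.

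The results are limited to four equal masses and the Newtonian potential. For a potential $1/r^\alpha$, the exponent $\frac13$ in Proposition \ref{alg} becomes $\alpha/(\alpha+2)$, and the estimates of Section \ref{sec5} would have to be redone. For five or more bodies in $\RR^3$ there are affine relations at every instant, and the single relation used here is not expected to give a sharp bound. We make no claim about these cases.

\end{document}
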